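\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathscr A}
\def\elle{\mathscr L}
\def\de{\partial}
\def\e{\varepsilon}
\def\O{\Omega}
\def\lan{\langle}
\def\ran{\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\dive{\operatorname{div}}

\title{Criteria for the maximum principle and for the solvability
of the Dirichlet problem for elliptic systems in Jordan domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\bf Abstract.}
We determine all the strongly elliptic second order systems with constant
coefficients for which the classical Dirichlet problem is well posed in
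every planar Jordan domain. First, we show that strict $L^p$-dissipativity
gives existence for data in $C^{0,2/p}$, and uniqueness in the same class.
Next we prove that at the endpoint $p=\infty$ only the trivial cases
survive. Existence for all continuous data, and likewise the
Agmon--Miranda maximum principle, holds if and only if the system splits
into real scalar equations. Uniqueness holds if and only if the system
is triangular. In particular, for every admissible Poisson ratio there is
a nonzero H\"older continuous elastic equilibrium which vanishes on the
whole boundary of a Jordan domain. Finally we show that the theorems of
Lebesgue and of Walsh--Lebesgue fail for every strongly elliptic complex
operator which is not a multiple of a real one.}

\section{Introduction}

We consider in the plane the operator
\[
A=\de_h(\A^{hk}\de_k),
\]
where $\A^{hk}$ are constant real $m\times m$ matrices and repeated indices
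$h,k$ are summed from $1$ to $2$. We write $\A(\xi)=\A^{hk}\xi_h\xi_k$ and
always assume strong ellipticity:
\begin{equation}\label{LH}
\lan\A(\xi)\lambda,\lambda\ran>0\qquad
(\xi\in\R^2\setminus\{0\},\ \lambda\in\R^m\setminus\{0\}).
\end{equation}
A complex system is regarded as a real one of twice the size. By a
\emph{solution} we mean a smooth $\R^m$-valued function with $Au=0$. The
classical Dirichlet problem in a bounded domain $\O$ is
\begin{equation}\label{D}
Au=0\ \text{ in }\O,\qquad u=f\ \text{ on }\de\O,\qquad u\in C(\overline\O).
\end{equation}

Put $\elle(u,v)=\int\lan\A^{hk}\de_ku,\de_hv\ran\,dx$ and let $p\ge2$. As in
\cite{CM05,CM06}, the operator $A$ is called $L^p$-dissipative if
\[
\elle(u,|u|^{p-2}u)\ge0\qquad\text{for all }u\in C^1_0(\R^2;\R^m).
\]
It is \emph{strictly} $L^p$-dissipative if $A-c\Delta$ has this property for
some $c>0$. By Plancherel's theorem this is always the case for $p=2$.

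Cialdea and Maz'ya \cite{CM06} found the exact range of $L^p$-dissipativity
of the two-dimensional elasticity operator
\[
Eu=\Delta u+(1-2\nu)^{-1}\nabla\dive u,\qquad \nu<1/2\ \text{ or }\ \nu>1 .
\]
Later work is surveyed in \cite{CM21}. Dindo\v s, Li and Pipher \cite{DLP}
used strict dissipativity to enlarge the range of solvability of the $L^q$
Dirichlet problem in Lipschitz domains.

Dissipativity is a substitute for the maximum modulus principle. Kresin and
Maz'ya proved that this principle, with constant one, holds only for systems
with an essentially scalar principal part (see \cite{KM}). In smooth domains,
however, strongly elliptic operators satisfy the weaker Agmon--Miranda
principle
\begin{equation}\label{AM}
\max_{\overline\O}|u|\le C\max_{\de\O}|u|,
\end{equation}
see \cite{Mi,Ag,KM}. Domains of Lipschitz type are treated in \cite{DK,VV}.

For the Laplacian in the plane no regularity is needed: by Lebesgue's theorem
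\cite{Le}, problem \eqref{D} is uniquely solvable for all continuous $f$ in
every bounded simply connected domain. It is natural to ask whether this
theorem and \eqref{AM} remain true for strongly elliptic systems. For one
equation with complex coefficients the question is tied to the work of
Paramonov and Fedorovskiy on polynomial approximation \cite{PF}, and it is
discussed as an open problem in \cite{MPF}. We know of no earlier answer,
either in that case or for $E$. Here we answer it for all systems.

Call $A$ \emph{diagonalizable} (respectively \emph{triangularizable}) if
there are invertible real matrices $B_1,B_2$ such that $B_1\A(\xi)B_2$ is
diagonal (respectively lower triangular) for all $\xi$. The diagonal entries
are then real scalar elliptic symbols. Thus a diagonalizable system is
obtained, by recombining equations and unknowns, from one which generates a
contraction semigroup in $L^\infty$.

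In Section \ref{s2} we show that strict $L^p$-dissipativity makes \eqref{D}
solvable for all $f\in C^{0,2/p}$, in any bounded simply connected domain,
and gives uniqueness in $C^{0,2/p}(\overline\O)$. We also prove that for
$m=2$ the necessary algebraic condition of \cite{CM06} is sufficient for
dissipativity.

Section \ref{s3} contains the basic construction. By corrugating the boundary
and adding a rapidly oscillating solution, we decrease the boundary values of
a given solution and hardly change it inside. Such iterations on snowflake
boundaries go back to Wolff's counterexamples for harmonic gradients in $\R^3$
\cite{Wo}. The gain here has a different origin: it comes from the coupling
of the equations.

The main results are Theorems \ref{t3} and \ref{t4} of Section \ref{s4}.
\emph{Problem \eqref{D} is solvable in all Jordan domains for all continuous
data if and only if $A$ is diagonalizable, and the same condition is
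necessary and sufficient for \eqref{AM}. Uniqueness holds in all Jordan
domains if and only if $A$ is triangularizable.}

Section \ref{s5} deals with elasticity. With $\kappa=(3-4\nu)^{-1}$, existence
and uniqueness hold for H\"older exponents
\[
\alpha>1-\sqrt{1-\kappa^2},
\]
and both fail for $\alpha\le c\kappa^2/\log(2/|\kappa|)$. So the criterion of
\cite{CM06} gives the order of the critical exponent up to a logarithm. We do
not determine its exact value. Section \ref{s6} concerns complex scalar
operators.

We use freely the interior estimates for $A$, and the solvability and
regularity up to the boundary of the Dirichlet problem in smooth domains.

\section{$L^p$-dissipativity and H\"older Boundary Data}\label{s2}

In this section $\O$ is a bounded simply connected domain and
$d(x)=\dist(x,\de\O)$. Ancona \cite{An} proved the Hardy inequality
\begin{equation}\label{hardy}
\int_\O g^2d^{-2}dx\le16\int_\O|\nabla g|^2dx\qquad(g\in H^1_0(\O)).
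\end{equation}

\begin{theorem}\label{t1}
Let $A$ be strictly $L^p$-dissipative, $p\ge2$, and put $\alpha=2/p$. Then
\eqref{D} has a solution for every $f\in C^{0,\alpha}(\de\O)$. At most one
solution belongs to $C^{0,\alpha}(\overline\O)$.
\end{theorem}

\begin{proof}
Let $\|\cdot\|_*$ be the norm of $L^p(\O,d^{-2}dx)$. Let $G\Subset\O$ be a
smooth open set, and let $w\in C^\infty(\overline G)$ vanish on $\de G$. We
extend $w$ and $Aw$ by zero. The dissipativity inequality extends to
$W^{1,p}_0(G)$ by density, and
\[
\lan\de_hw,\de_h(|w|^{p-2}w)\ran\ge 4(p-1)p^{-2}\,\big|\nabla|w|^{p/2}\big|^2 .
\]
Hence \eqref{hardy} gives
$\|w\|_*^p\le C\elle(w,|w|^{p-2}w)\le C\int|Aw|\,|w|^{p-1}dx$. By H\"older's
inequality,
\begin{equation}\label{apriori}
\|w\|_*\le C\|d^2Aw\|_* ,
\end{equation}
with $C$ independent of $G$.

\emph{Existence.} Let $F\in C^{0,\alpha}(\R^2)$ be a Whitney extension of $f$.
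It is smooth in $\O$ and $|\nabla^2F|\le Cd^{\alpha-2}$. Since $\alpha p=2$,
we have $\|d^2AF\|_*<\infty$. Solve $Aw_j=-AF$ with zero boundary values in
smooth sets $G_j$ exhausting $\O$. By \eqref{apriori} a subsequence converges
weakly to some $w$ with $\|w\|_*<\infty$, and $u=F+w$ is a solution. Apply the
interior estimate to $u-F(x)$ in the disc $B=B(x,d(x)/2)$:
\[
|u(x)-F(x)|\le C\Big(\int_B|w|^pd^{-2}\Big)^{1/p}+Cd(x)^\alpha .
\]
The right-hand side tends to zero with $d(x)$.

\emph{Uniqueness.} If a solution $u\in C^{0,\alpha}(\overline\O)$ vanishes on
$\de\O$, then $|u|\le Cd^\alpha$, so $\|u\|_*<\infty$. Take smooth cut-off
functions $\chi_\e$, equal to $0$ for $d\le\e$ and to $1$ for $d\ge2\e$, with
$|\nabla^j\chi_\e|\le C\e^{-j}$. By \eqref{apriori} and the interior gradient
estimate,
\[
\|\chi_\e u\|_*^p\le C\int_{\e\le d\le2\e}(|u|^p+d^p|\nabla u|^p)\,d^{-2}dx
\le C\int_{d\le3\e}|u|^pd^{-2}dx\to0 .\qedhere
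\]
\end{proof}

For two components, and so for anisotropic plane elasticity, the hypothesis
can be checked algebraically.

\begin{theorem}\label{t2}
Let $m=2$ and $p>2$. Suppose that
\begin{equation}\label{alg}
\lan\A(\xi)\lambda,\ \lambda+(p-2)\lan\lambda,\omega\ran\omega\ran\ge0
\qquad(\xi,\lambda,\omega\in\R^2,\ |\omega|=1).
\end{equation}
Then $A$ is $L^p$-dissipative. If the inequality is strict for
$\xi,\lambda\ne0$, then $A$ is strictly $L^p$-dissipative.
\end{theorem}

\begin{proof}
Assume strict inequality. For a $2\times2$ matrix $X$ with columns $X_h$ put
\[
Q_\omega(X)=\lan\A^{hk}X_k,\ X_h+(p-2)\lan X_h,\omega\ran\omega\ran .
\]
This form is positive on the nonzero matrices with $\det X=0$. By Finsler's
lemma \cite{Fi}, $Q_\omega+t\det$ is positive definite for some real $t$. A
partition of unity on the circle lets us choose $t=t(\omega)$ continuous. The
function $g(v)=|v|^{p-2}t(v/|v|)$, $g(0)=0$, is continuous, and
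\[
\elle(u,|u|^{p-2}u)\ge-\int g(u)\det\nabla u\,dx .
\]
The last integral is zero. Indeed, for smooth $g$ and $u$ the integrand is the
exact form $d(G(u)\,du_2)$, where $\de_1G=g$, and the general case follows by
approximation. So $A$ is dissipative.

For small $c>0$ the argument applies to $A-c\Delta$ as well. If \eqref{alg} is
not strict, apply it to $A+c\Delta$ and let $c\to0$.
\end{proof}

\begin{remark}
After the substitution
$\lambda\mapsto\lambda+(p/2-1)\lan\lambda,\omega\ran\omega$, condition
\eqref{alg} is the real form of the necessary condition in
\cite[Theorem 2]{CM06}. The treatment of $E$ in that paper also rests on the
vanishing of the integral of the Jacobian.
\end{remark}

\section{Corrugation of the Boundary}\label{s3}

We write $x^\perp=(-x_2,x_1)$, and $a\cdot b=\sum a_ib_i$ for $a,b\in\C^m$.
For a unit vector $\tau\in\R^2$ define real matrices $\A_j$ by
\[
\A(\tau+\zeta\tau^\perp)=\A_0+\zeta\A_1+\zeta^2\A_2 .
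\]

\subsection{The half-plane}

The first lemma is standard. We include its short proof.

\begin{lemma}\label{l1}
There is a unique complex matrix $S=S(\tau)$ with spectrum in the open upper
half-plane such that
\begin{equation}\label{solv}
\A_2S^2+\A_1S+\A_0=0 .
\end{equation}
It depends smoothly on $\tau$, and $\Im S$ is invertible.
\end{lemma}

\begin{proof}
Let $D_t=-i\,d/dt$. The equation $(\A_2D_t^2+\A_1D_t+\A_0)v=0$ is equivalent
to a system $D_tV=\mathcal MV$ for $V=(v,D_tv)$. The matrix $\mathcal M$ is
real and, by \eqref{LH}, has no real eigenvalues. Its spectral subspaces
$\mathcal E_+$ and $\mathcal E_-=\overline{\mathcal E_+}$, corresponding to
the two half-planes, have dimension $m$ and depend smoothly on $\tau$.

Suppose $V(0)\in\mathcal E_+$ and $v(0)=0$. Then $v$ decays exponentially as
$t\to+\infty$. Multiply the equation by $\overline v$, integrate over $t>0$,
and extend $v$ by zero. Plancherel's theorem and \eqref{LH} give $v=0$. Hence
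$\mathcal E_+$ is a graph $\{(c,Sc):c\in\C^m\}$.

A graph is $\mathcal M$-invariant exactly when \eqref{solv} holds, and then
$\mathcal M$ acts on it as $S$. This proves existence and uniqueness. Finally,
$\mathcal E_+\cap\mathcal E_-=\{0\}$ means that $S-\overline S$ is injective.
\end{proof}

Put
\[
Z_\tau(x)=\lan x,\tau\ran I+\lan x,\tau^\perp\ran S(\tau),\qquad
K_\tau(x)=Z_\tau(x)^{-3}\qquad(x\ne0).
\]
We have $AK_\tau=12(\A_0+\A_1S+\A_2S^2)Z_\tau^{-5}=0$. The residue theorem
gives
\begin{equation}\label{res}
\int_\R(\theta S-\sigma I)^{-3}e^{ij\sigma}d\sigma=\pi ij^2e^{ij\theta S}
\qquad(\theta>0,\ j=1,2).
\end{equation}
The constants in the rest of this section depend only on $m$ and on upper
bounds for
\begin{equation}\label{bounds}
\|S\|,\qquad \|dS/d\tau\|,\qquad |x|\,\|Z_\tau(x)^{-1}\| .
\end{equation}
In particular $\|K_\tau(x)\|+\|\de_\tau K_\tau(x)\|+|x|\,\|\nabla K_\tau(x)\|
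\le C|x|^{-3}$.

We call a unit vector $e\in\R^m$ a \emph{scalar direction} if there are
$b\in\R^m\setminus\{0\}$ and a real quadratic form $a$ such that
\begin{equation}\label{scal}
b^T\A(\xi)=a(\xi)\,e^T\qquad\text{for all }\xi .
\end{equation}
In that case $\lan u,e\ran$ satisfies a real scalar equation whenever $Au=0$.
The coupling in the direction of a unit vector $e$ is measured by
\[
P(\tau,e)=S^Te-(e\cdot S^Te)\,e\in\C^m .
\]
Note that $e\cdot P=0$. We set $P(\tau,v)=P(\tau,v/|v|)$ for $v\ne0$, and
$P(\tau,0)=0$.

\begin{lemma}\label{l2}
If $P(\tau,e)=0$ for some $\tau$, then $e$ is a scalar direction.
\end{lemma}

\begin{proof}
We have $e^TS=\zeta e^T$ for some $\zeta\in\C$. Put $a_1=-2\Re\zeta$,
$a_0=|\zeta|^2$ and $b^T=e^T\A_2^{-1}$. Then $e^T(S^2+a_1S+a_0I)=0$.
Subtract this from \eqref{solv} multiplied by $b^T$:
\[
(b^T\A_1-a_1e^T)S+(b^T\A_0-a_0e^T)=0 .
\]
Both brackets are real and $\Im S$ is invertible. So the first bracket
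vanishes, and then the second. This is \eqref{scal}.
\end{proof}

For $\delta>0$ and $v\in\R^m$ let $P=P(\tau,v)$ and define
\[
c_1(\tau,v)=2i\delta^2|v|\,\overline P,\qquad c_2(\tau,v)=\delta^3|P|^2v,
\qquad
\Phi(y,t)=\Re\sum_{j=1}^2e^{ijy}e^{ijtS}c_j .
\]
In the coordinates along $\tau$ and $\tau^\perp$, the function $v+\Phi$ is a
solution which tends to $v$ as $t\to+\infty$. The next lemma shows that, when
$P\ne0$, its modulus is smaller than $|v|$ along a whole sinusoid.

\begin{lemma}\label{l3}
There is $\delta\in(0,1/16]$ such that, with $\eta=\delta^3/2$,
\[
|v+\Phi(y,\delta\cos y)|\le(1-\eta|P(\tau,v)|^2)\,|v|
\qquad\text{for all }\tau,v,y .
\]
\end{lemma}

\begin{proof}
We may take $v=e$, $|e|=1$. Write $S^Te=\zeta e+P$. The function
$g(t)=e\cdot e^{itS}\overline P$ satisfies
\[
g(0)=0,\qquad g'=i\zeta g+iP\cdot e^{itS}\overline P .
\]
Hence $g(t)=it|P|^2+O(t^2|P|^2)$ for $|t|\le1$. At $t=\delta\cos y$ we get
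\[
e\cdot\Phi=\delta^3|P|^2(-2\cos^2y+\cos2y)+O(\delta^4|P|^2)
=-\delta^3|P|^2+O(\delta^4|P|^2).
\]
Moreover $|\Phi|\le C\delta^2|P|$. Therefore, for small $\delta$,
\[
|e+\Phi|^2\le1-2\delta^3|P|^2+C\delta^4|P|^2\le1-\delta^3|P|^2 .\qedhere
\]
\end{proof}

From now on $\delta$ and $\eta$ are fixed.

\subsection{Curved boundaries}

Let $D$ be a smooth Jordan domain. Let $\gamma:\R/\ell\mathbb Z\to\de D$ be
the parametrization by arc length for which $\gamma'^\perp$ is the inner
normal. We say that $D$ is \emph{$\rho$-regular} if
\begin{equation}\label{reg}
|\gamma''|\le1/\rho,\qquad
|\gamma(s)-\gamma(s')|\ge\tfrac12\min(|s-s'|,\rho),
\end{equation}
where $|s-s'|$ is the distance in $\R/\ell\mathbb Z$. Every smooth Jordan
domain is $\rho$-regular for all small $\rho$. Since the total curvature is at
least $2\pi$, we have $\ell\ge2\pi\rho$.

By \eqref{reg}, a disc of radius $R<\rho/4$ contains a part of $\de D$ of
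length at most $8R$. By a covering argument, the length in a disc of any
radius $R$ is at most $CR\max(1,R/\rho)$. Summing over dyadic annuli, we find
\begin{equation}\label{tail}
\int_{|x-\gamma(s)|\ge R}|x-\gamma(s)|^{-j}ds\le CR^{1-j}\max(1,R/\rho)
\qquad(j=3,4).
\end{equation}

\begin{lemma}\label{l4}
There are constants $c_0\in(0,1/8]$ and $C_0\ge1$ with the following property.
Let $D$ be $\rho$-regular, and let $u$ be a solution near $\overline D$ with
\[
|u|\le M\ \text{ on }\de D,\qquad |\nabla u|\le M/\rho\ \text{ in }\overline D .
\]
Let $0<q\le1/128$ and $\rho_*=c_0q\rho$. Then there are a $\rho_*$-regular
domain $D_*\Subset D$, a parametrization $\gamma_*:\R/\ell\mathbb Z\to\de D_*$
and a solution $\varphi$ in $D$ such that:
\begin{itemize}
\item[(a)] $|\gamma_*-\gamma|\le2q\rho$ and $1/2\le|\gamma_*'|\le2$, and $D_*$
contains every $x\in D$ with $\dist(x,\de D)\ge\rho$;
\item[(b)] at these points
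$|\varphi(x)|\le C_0Mq^2\rho/\dist(x,\de D)$;
\item[(c)] $|\varphi|\le C_0M$ and $|\nabla\varphi|\le M/(4\rho_*)$ in the
closed $\rho_*$-neighbourhood of $D_*$;
\item[(d)] with $v(s)=u(\gamma(s))$,
\[
|(u+\varphi)(\gamma_*(s))|\le
\big(1-\eta|P(\gamma'(s),v(s))|^2\big)|v(s)|+C_0qM .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The curve.} Choose $\e\in[q\rho/2,q\rho]$ such that $\ell/(2\pi\e)$ is an
integer. Put $\tau=\gamma'$ and
\[
N(s)=(\gamma(s+\e)-\gamma(s))^\perp,\qquad
\theta(s)=1+\delta\cos(s/\e),\qquad \gamma_*=\gamma+\theta N .
\]
Then $|N|\le\e$, $|N-\e\tau^\perp|\le\e^2/(2\rho)$, $|N'|\le\e/\rho$ and
$|N''|\le2/\rho$. Consequently
\[
|\gamma_*-\gamma|\le2\e,\qquad|\gamma_*'-\gamma'|\le1/8,\qquad
|\gamma_*''|\le1/(2\e),
\]
and the curvature of $\gamma_*$ is at most $1/\e$.

If $|s-s'|\le\rho/8$, then $\gamma_*'$ stays within $1/4$ of $\tau(s)$ between
$s$ and $s'$. So the chord of $\gamma_*$ is at least $\frac34|s-s'|$, while
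the arc is at most $\frac98|s-s'|$. If $|s-s'|\ge\rho/8$, then
\[
|\gamma_*(s)-\gamma_*(s')|\ge\rho/16-4\e\ge\rho/32 .
\]
Thus $\gamma_*$ bounds a Jordan domain $D_*$, which is $\rho_*$-regular
because $\rho_*\le\e/4$.

Fix $s_0$ and write $\tau_0=\tau(s_0)$, $\theta_0=\theta(s_0)$,
$x=\gamma_*(s_0)$. The chords $\gamma(s)-\gamma(s_0)$ with
$0<|s-s_0|\le\rho/8$ are almost parallel to $\tau_0$. The remaining ones have
length at least $\rho/16$. Hence the segment from $\gamma(s_0)$ to $x$, which
starts inwards, does not meet $\de D$ again. It follows that $D_*\Subset D$ and
\begin{equation}\label{uvar}
|u(x)-v(s_0)|\le2qM .
\end{equation}
The linear homotopy from $\gamma$ to $\gamma_*$ stays within $2\e$ of $\de D$.
Comparing winding numbers completes the proof of (a).

For $s=s_0+\e\sigma$ with $|\sigma|\le\rho/(8\e)$, Taylor's formula gives
\begin{equation}\label{taylor}
\frac{x-\gamma(s)}{\e}=\theta_0\tau_0^\perp-\sigma\tau_0+r,\qquad
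|r|\le\min\Big(q(1+\sigma^2),\ \tfrac18\sqrt{1+\sigma^2}\Big).
\end{equation}
For the other values of $s$ we have $|x-\gamma(s)|\ge\rho/32$. In particular
$\dist(D_*,\de D)\ge\e/2$.

\emph{The solution.} Put
\[
b_j(s)=(\pi ij^2)^{-1}e^{-ijS(\tau(s))}c_j(\tau(s),v(s))\qquad(j=1,2).
\]
The functions $c_j$ are smooth for $v\ne0$ and positively homogeneous of degree
one in $v$. So $|b_j|\le CM$, and $b_j$ has Lipschitz constant at most
$CM/\rho$. Define
\[
\varphi(z)=\e^2\Re\sum_{j=1}^2\int_0^\ell
K_{\tau(s)}(z-\gamma(s))\,b_j(s)\,e^{ijs/\e}\,ds\qquad(z\in D).
\]
This is a solution. With $R=\dist(z,\de D)$, estimate \eqref{tail} yields
\[
|\varphi(z)|+R|\nabla\varphi(z)|\le CM\e^2R^{-2}\max(1,R/\rho).
\]
This proves (b). In the $\rho_*$-neighbourhood of $D_*$ we have $R\ge\e/4$, so
$|\varphi|\le CM$ and $|\nabla\varphi|\le CM/\e\le2Cc_0M/\rho_*$ there. Choosing
$c_0$ small, we obtain (c).

It remains to evaluate $\varphi$ at $x=\gamma_*(s_0)$. By \eqref{tail}, the
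range $|s-s_0|\ge\rho/8$ contributes $O(q^2M)$. On the remaining range we
substitute $s=s_0+\e\sigma$. By \eqref{taylor}, the bounds for $K$ and the
Lipschitz bounds for $\tau$ and $b_j$,
\[
\big|\e^3K_{\tau(s)}(x-\gamma(s))b_j(s)
-(\theta_0S(\tau_0)-\sigma I)^{-3}b_j(s_0)\big|\le\frac{CqM}{1+\sigma^2}.
\]
Extending the integral of the second term to all $\sigma\in\R$ costs
$O(q^2M)$. Now \eqref{res} gives
\[
\varphi(x)=\Phi(y,\delta\cos y)+O(qM),\qquad y=s_0/\e,
\]
where $\Phi$ corresponds to $\tau_0$ and $v(s_0)$. Lemma \ref{l3} and
\eqref{uvar} prove (d).
\end{proof}

\section{The Dirichlet Problem in Jordan Domains}\label{s4}

\subsection{Existence and the maximum principle}

In the next lemma $C^{0,0}$ stands for the space of continuous functions with
the maximum norm.

\begin{lemma}\label{l5}
Let $0\le\alpha<1$. Suppose that for all $r,\e>0$ there are a smooth Jordan
domain $D$ of perimeter at most $r$, a point $x\in D$ and a solution $u$ near
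$\overline D$ such that
\[
\|u\|_{C^{0,\alpha}(\de D)}<\e|u(x)| .
\]
Then there are a Jordan domain $\O$ with rectifiable boundary and a function
$f\in C^{0,\alpha}(\de\O)$ for which \eqref{D} has no solution.
\end{lemma}

\begin{proof}
We first note that, for a smooth domain $D$, a point $x\in D$ and any solution
$U\in C(\overline D)$,
\begin{equation}\label{poisson}
|U(x)|\le C(D,x)\int_{\de D}|U|\,ds .
\end{equation}
Indeed, let $w$ be a column of the Green matrix of $A^*$ with pole at $x$. It
is smooth in $\overline D\setminus\{x\}$ and vanishes on $\de D$. Test $AU=0$
with $\chi_\e w$, where $\chi_\e$ is a cut-off function for $D$ as in the proof
of Theorem \ref{t1}. In the layer where $\chi_\e$ is not constant,
$|A^*(\chi_\e w)|\le C/\e$. Letting $\e\to0$ gives \eqref{poisson}.

Let $Q_j=(2^{-j},2^{1-j})^2$, $j\ge1$. By hypothesis, after a translation and
a normalization, we find $D_j,x_j,u_j$ with the following properties: $D_j$
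lies in the concentric half of $Q_j$, its perimeter is at most $2^{-j}$, and
\[
\|u_j\|_{C^{0,\alpha}(\de D_j)}\le4^{-j},\qquad|u_j(x_j)|=j .
\]
Extend $u_j|_{\de D_j}$ to a function $f_j$ supported in $Q_j$ with
$\|f_j\|_{C^{0,\alpha}(\R^2)}\le C2^{-j}$. Put $f=\sum f_j$.

Take a short open arc $I_j\subset\de D_j$ around a lowest point of
$\overline D_j$, of length at most $1/C(D_j,x_j)$. Join $I_j$ by a vertical
channel to the upper side of the square $(0,1)\times(-1,0)$. If $I_j$ is short
enough, the channel meets $\overline D_j$ only along $I_j$. The square, the
channels and the domains $D_j$ together form a Jordan domain $\O$ with
rectifiable boundary, and $\de D_j\setminus I_j\subset\de\O$.

Suppose that $U$ solves \eqref{D}. Then $U-u_j$ vanishes on
$\de D_j\setminus I_j$, so \eqref{poisson} gives
$|U(x_j)-u_j(x_j)|\le\max|U|+1$. Thus $j\le2\max|U|+1$ for all $j$, which is
impossible.
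\end{proof}

\begin{theorem}\label{t3}
The following statements are equivalent.
\begin{itemize}
\item[(i)] Problem \eqref{D} has a solution for every Jordan domain $\O$ and
every $f\in C(\de\O)$.
\item[(ii)] For every Jordan domain $\O$ there is a constant $C$ such that
\eqref{AM} holds for all solutions $u\in C(\overline\O)$.
\item[(iii)] Inequality \eqref{AM} holds with the same constant in all smooth
Jordan domains.
\item[(iv)] $A$ is diagonalizable.
\end{itemize}
If {\rm(iv)} fails, then {\rm(i)} and {\rm(ii)} fail in a domain with
rectifiable boundary.
\end{theorem}

\begin{proof}
\emph{Sufficiency of} (iv). Each component of $B_2^{-1}u$ satisfies a real
scalar equation, which is Laplace's equation after a linear change of the
independent variables. The scalar maximum principle and Lebesgue's theorem give
(i)--(iii).

\emph{Necessity of} (iv). By Theorem \ref{t1} with $p=2$, problem \eqref{D} is
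solvable for Lipschitz data. By density, \eqref{AM} in a Jordan domain implies
solvability there for all continuous data. So it suffices to prove that (i) and
(iii) fail when $A$ is not diagonalizable.

Suppose that some scalar directions $e_1,\dots,e_m$ form a basis. Then so do
the corresponding vectors $b_j$ in \eqref{scal}, because $\A(\xi)$ is
invertible. Taking $b_j^T$ as the rows of $B_1$ and $e_j^T$ as the rows of
$B_2^{-1}$ diagonalizes $A$. Hence, if $A$ is not diagonalizable, there is a
unit vector $z$ orthogonal to all scalar directions.

Let $H$ be the supremum of $\lan u(x),z\ran$ over all smooth Jordan domains
$D$, points $x\in D$ and solutions $u$ near $\overline D$ with $|u|\le1$ on
$\de D$. Clearly $H\ge1$. We claim that $H=\infty$.

Assume that $H<\infty$ and put $a=1/(4H)$. By Lemma \ref{l2} and compactness,
there is $\mu>0$ such that $|P(\tau,e)|\ge\mu$ whenever $|e|=1$ and
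$\lan e,z\ran\ge a/2$. Let $t=\min(a,\eta\mu^2)$. For an admissible triple
$(D,x,u)$ consider the solution $v=u+tz$.

At boundary points where $\lan u,z\ran\ge a$, we have
$\lan v,z\ran\ge a|v|/2$. Therefore
\[
(1-\eta|P(\tau,v)|^2)|v|\le(1-t)(1+t)\le1 .
\]
At the other boundary points $|v|^2\le1+2ta+t^2$, so $|v|\le1+\frac32ta$.

Apply Lemma \ref{l4} to $v$, with $M=2$ and with $\rho\le\dist(x,\de D)$ small
enough. We obtain $x\in D_*$, $|\varphi(x)|\le2C_0q^2$, and
\[
|v+\varphi|\le1+\tfrac32ta+2C_0q\qquad\text{on }\de D_* .
\]
Use the definition of $H$ for $v+\varphi$ in $D_*$, and let $q\to0$:
\[
\lan u(x),z\ran+t\le H(1+\tfrac32ta)=H+\tfrac38t .
\]
Taking the supremum over $(D,x,u)$ gives $t\le\frac38t$, a contradiction.

Thus $H=\infty$, and (iii) fails. Since $A$ is invariant under dilations, the
hypothesis of Lemma \ref{l5} holds with $\alpha=0$. So (i) fails in a domain
with rectifiable boundary.
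\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{l6}
If $A$ is not triangularizable, there are a subspace $W\ne\{0\}$ of $\R^m$ and
a strongly elliptic system $A'$ for $W$-valued functions such that $A'$ has no
scalar direction and $A'u=0$ implies $Au=0$.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=1$ there is nothing to prove. If $A$ has no
scalar direction, take $A'=A$.

Otherwise let $e,b$ satisfy \eqref{scal}. Then $\A(\xi)$ maps $e^\perp$ into
$b^\perp$ (orthogonal complements in $\R^m$). We have
$a(\xi)\lan e,b\ran=\lan\A(\xi)b,b\ran>0$ for $\xi\ne0$. So the orthogonal
projection $\Pi$ onto $e^\perp$ maps $b^\perp$ bijectively onto $e^\perp$.

The system with symbol $\Pi\A(\xi)|_{e^\perp}$ is strongly elliptic, and its
solutions are solutions of $A$. It is not triangularizable. For otherwise
$\A(\xi):e^\perp\to b^\perp$ would be triangular in suitable bases, and adding
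one vector to each basis would triangularize $A$. Apply the induction
hypothesis to this system.
\end{proof}

\begin{theorem}\label{t4}
Problem \eqref{D} has at most one solution in every Jordan domain if and only
if $A$ is triangularizable. If $A$ is not triangularizable, there is $\alpha>0$
such that:
\begin{itemize}
\item[(a)] in some Jordan domain $\O$ there is a nonzero solution
$u\in C^{0,\alpha}(\overline\O)$ with $u=0$ on $\de\O$;
\item[(b)] in some Jordan domain with rectifiable boundary, \eqref{D} has no
solution for some $f\in C^{0,\alpha}$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Sufficiency.} Let a solution vanish on $\de\O$. By the scalar maximum
principle the first component of $B_2^{-1}u$ is zero, then the second, and so
on.

\emph{Necessity.} We prove (a) and (b). By Lemma \ref{l6}, in constructing
solutions we may assume that $A$ has no scalar direction. Lemma \ref{l2} then
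gives
\[
\mu=\min\{|P(\tau,e)|:|\tau|=|e|=1\}>0,
\]
and $\eta\mu^2\le1$ by Lemma \ref{l3}. Put
\begin{equation}\label{param}
\lambda=1-\frac{\eta\mu^2}2,\quad
q=\min\Big(\frac1{128},\frac{\eta\mu^2}{2C_0}\Big),\quad
\beta=c_0q,\quad
\alpha=\frac{\log(1/\lambda)}{2\log(1/\beta)} .
\end{equation}
Thus $\lambda=\beta^{2\alpha}\ge1/2$ and $0<\alpha<1$. Let $\rho_j=\beta^j/2$.

Start with the unit disc $D_0$ and a constant unit vector $u_0$. Apply Lemma
\ref{l4} repeatedly, with $M=\lambda^j$ and $\rho=\rho_j$. We obtain
$\rho_j$-regular domains $D_j$ with $D_{j+1}\Subset D_j$, and solutions
$u_{j+1}=u_j+\varphi_j$ in $D_j$, such that
\begin{equation}\label{ind}
|u_j|\le\lambda^j\ \text{ on }\de D_j,\qquad
|\nabla u_j|\le\lambda^j/\rho_j\ \text{ in }\overline D_j .
\end{equation}
Indeed, the first bound passes from $j$ to $j+1$ by part (d) of the lemma,
since $1-\eta\mu^2+C_0q\le\lambda$. The second does so by part (c), since
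$\rho_j^{-1}+(4\rho_{j+1})^{-1}\le\lambda/\rho_{j+1}$.

The boundary moves in total by at most $\sum2q\rho_j<1/2$. So $0\in D_j$ and
$\dist(0,\de D_j)\ge1/2$ for all $j$. By part (b) of the lemma,
$\sum|\varphi_j(0)|\le2C_0q^2\le1/2$. Hence
\begin{equation}\label{centre}
|u_j(0)|\ge1/2 .
\end{equation}

Composing the correspondences $\gamma(s)\mapsto\gamma_*(s)$, we get
parametrizations $g_j$ of $\de D_j$ by the unit circle, with
$|g_{j+1}-g_j|\le2q\rho_j$. They converge to a continuous map $g$, and
\begin{equation}\label{close}
|g-g_j|\le4q\rho_j .
\end{equation}
Let $s\ne s'$. The distance along $\de D_j$ between $g_j(s)$ and $g_j(s')$ is
at least $2^{-j}|s-s'|$, which exceeds $\rho_j$ for large $j$. For such $j$,
\eqref{reg} and \eqref{close} give
\[
|g(s)-g(s')|\ge\rho_j/2-8q\rho_j>0 .
\]
So $g$ is a Jordan curve. It lies in every $\overline D_j$ and winds once
around the origin. Its interior $\O$ therefore satisfies $0\in\O$ and
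$\overline\O\subset\overline D_j$ for all $j$.

By part (c) of the lemma, for $x,x'\in\overline D_{j+1}$,
\[
|\varphi_j(x)-\varphi_j(x')|\le C\lambda^j\min(1,|x-x'|/\rho_{j+1}).
\]
Hence $\|\varphi_j\|_{C^{0,\alpha}(\overline D_{j+1})}\le C'\beta^{j\alpha}$,
with $C'$ independent of $j$. So the norms
$\|u_j\|_{C^{0,\alpha}(\overline D_j)}$ are bounded, and $u_j$ converges in
$C^{0,\alpha}(\overline\O)$ to a solution $u$. By \eqref{ind} and
\eqref{close},
\[
|u_j(g(s))|\le\lambda^j+C''\rho_j^\alpha\to0 .
\]
Thus $u=0$ on $\de\O$, while $|u(0)|\ge1/2$ by \eqref{centre}. This proves (a).

By \eqref{reg} and \eqref{ind}, the H\"older seminorm of $u_j$ on $\de D_j$ is
at most $C\lambda^j\rho_j^{-\alpha}\le2C\beta^{j\alpha}$. The perimeter of
$D_j$ is at most $2\pi2^j$. Given $r>0$, dilate $D_j$ by the factor
$r2^{-j}/(2\pi)$. The perimeter becomes at most $r$, and the $C^{0,\alpha}$
norm of the boundary values becomes at most
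\[
\lambda^j+C(r)(2\beta)^{j\alpha}\to0 .
\]
In view of \eqref{centre}, Lemma \ref{l5}, applied to the original operator,
gives (b).
\end{proof}

\section{Plane Elasticity}\label{s5}

Recall that $\kappa=(3-4\nu)^{-1}$. In the range of strong ellipticity,
$0<|\kappa|<1$.

\begin{theorem}\label{t5}
Let $A=E$.
\begin{itemize}
\item[(a)] If $1-\sqrt{1-\kappa^2}<\alpha\le1$, then in every bounded simply
connected domain \eqref{D} has a solution for each $f\in C^{0,\alpha}(\de\O)$,
and it has at most one solution in $C^{0,\alpha}(\overline\O)$.
\item[(b)] There is an absolute constant $c>0$ such that, if
$0<\alpha\le c\kappa^2/\log(2/|\kappa|)$, each of these two assertions fails in
some Jordan domain.
\end{itemize}
In particular, for no admissible $\nu$ does \eqref{AM} hold in all Jordan
domains.
\end{theorem}

\begin{proof}
By \cite[Corollary 1]{CM06}, $E$ is strictly $L^p$-dissipative if and only if
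\[
\Big(1-\frac2p\Big)^2<\frac{8(\nu-1)(2\nu-1)}{(3-4\nu)^2}=1-\kappa^2 .
\]
Theorem \ref{t1} with $p=2/\alpha$ gives (a).

To prove (b), let $w=\tau+i\tau^\perp$, so that $w\cdot w=0$, and let
$k=(1-2\nu)^{-1}$. Then
\[
\A_0-\A_2+i\A_1=k\,ww^T,\qquad(i\A_1-2\A_2)w=-(2+k)w .
\]
Since $\kappa=k/(2+k)$, the matrix
\begin{equation}\label{Slame}
S=i(I+\kappa\,ww^T)
\end{equation}
satisfies \eqref{solv}. Its only eigenvalue is $i$. For a real unit vector $e$,
\[
P(\tau,e)=i\kappa\,(w\cdot e)(w\cdot e^\perp)\,e^\perp,\qquad
|P(\tau,e)|=|\kappa| .
\]
So the construction in Theorem \ref{t4} applies with $\mu=|\kappa|$.

For $x=y\tau+t\tau^\perp$ we have
\[
Z_\tau(x)^{-1}=(y+it)^{-1}I-i\kappa t(y+it)^{-2}ww^T .
\]
Hence the quantities \eqref{bounds} are bounded uniformly in $\kappa$, and
$\eta,c_0,C_0$ may be taken to be absolute constants. The exponent in
\eqref{param} is then at least $c\kappa^2/\log(2/|\kappa|)$.
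\end{proof}

The construction also covers the incompressible limit $\nu=1/2$.

\begin{corollary}
There is a Jordan domain $\O$ carrying a nonzero solution of the Stokes system
$\Delta u=\nabla\pi$, $\dive u=0$, such that $u$ is H\"older continuous in
$\overline\O$ and vanishes on $\de\O$. Moreover, the inequality
\[
\max_{\overline D}|\nabla\psi|\le C\max_{\de D}|\nabla\psi|
\]
for biharmonic functions $\psi$ does not hold with the same constant in all
smooth Jordan domains $D$.
\end{corollary}

\begin{proof}
Take $\kappa=1$ in \eqref{Slame}. Then $|P|=1$, and
\[
\tau^T+(\tau^\perp)^TS=0,\qquad I+S^2=-2ww^T,\qquad w^TS=iw^T .
\]
It follows that, for $b\in\C^2$,
\[
\dive(K_\tau b)=0,\qquad
\Delta(K_\tau b)=\nabla\big(6(y+it)^{-4}\,w\cdot b\big).
\]
Lemma \ref{l4} and the proof of Theorem \ref{t4}(a) use the equation only
through three facts: it is linear, it is satisfied by constants and by the real
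parts of the translates of $K_\tau b$, and it is preserved by locally uniform
limits. All three hold for the system $\dive u=0$,
$\Delta(\de_1u_2-\de_2u_1)=0$. In a simply connected domain this is the Stokes
system, and the first assertion follows. For the second, apply \eqref{ind} and
\eqref{centre} to the stream functions of the fields $u_j$.
\end{proof}

\section{Scalar Operators with Complex Coefficients}\label{s6}

Let $A=a^{hk}\de_h\de_k$ be a complex scalar operator with
$\Re(a^{hk}\xi_h\xi_k)>0$ for $\xi\ne0$. Suppose that $A$ is not a constant
multiple of a real operator. Then \eqref{scal} is impossible for the associated
real $2\times2$ system. So this system has no scalar direction and is not
triangularizable. By Theorem \ref{t4}, both the existence and the uniqueness
parts of Lebesgue's theorem fail for $A$.

The Walsh--Lebesgue theorem concerns a compact set $X$ in the plane. It states
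that harmonic polynomials approximate uniformly all the functions continuous on
$X$ and harmonic in its interior if and only if $\de X$ is the boundary of the
unbounded component of $\R^2\setminus X$. Whether this criterion extends to
strongly elliptic operators is the approximation problem mentioned in the
Introduction \cite{PF,MPF}. It does not extend.

\begin{corollary}
For every operator $A$ as above there is a Jordan curve $\Gamma$ surrounding
the origin such that the polynomial solutions of $Au=0$ are dense in
$C(\Gamma\cup\{0\})$.
\end{corollary}

\begin{proof}
Let $D_j$, $\O$ and $u$ be as in the proof of Theorem \ref{t4}(a), and let
$\Gamma=\de\O$. Every solution in $D_j$ has the form
$f_1(x_1+\zeta_1x_2)+f_2(x_1+\zeta_2x_2)$. Here $\zeta_1,\zeta_2$ are the
characteristic roots, which lie in opposite half-planes, and $f_1,f_2$ are
holomorphic. By Runge's theorem, such a solution is a uniform limit on
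$\overline\O$ of polynomial solutions. Hence so is $u$, which vanishes on
$\Gamma$ but not at the origin. It therefore suffices to approximate a given
$F\in C_0^\infty(\R^2)$ on $\Gamma$ by solutions in the domains $D_j$.

Let $w\in H^1_0(D_j)$ solve $Aw=-AF$, and let $d$ be the distance to
$\de D_j$. For $0<\theta<1$ and $\e>0$ put $\omega=(d+\e)^{-\theta}$ and
$v=\omega w$. We have $|\nabla\log\omega|\le\theta/d$. By \eqref{hardy} and the
coercivity of $\elle$ on $H^1_0$,
\[
(c-C\theta)\|\nabla v\|_2^2\le\elle(w,\omega v)
=\int\lan AF,\omega v\ran\,dx\le C_F\|\nabla v\|_2 .
\]
The constants are independent of $j$ and $\e$. Fix $\theta$ small, use
\eqref{hardy} again and let $\e\to0$. We get
$\int|w|^2d^{-2-2\theta}dx\le C$.

The interior estimate, used as in Theorem \ref{t1}, now gives
$|w|\le Cd^\theta$ uniformly in $j$. By \eqref{close}, $d\le4q\rho_j$ on
$\Gamma$. So the solutions $F+w$ converge to $F$ uniformly on $\Gamma$ as
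$j\to\infty$.
\end{proof}

\begin{remark}
In this scalar case, a solution vanishing on $\Gamma$ is a sum of two
functions, holomorphic for different conformal structures, which cancel at the
boundary. This is akin to the functions attached by Browder and Wermer
\cite{BW} to singular conformal weldings.
\end{remark}

\end{document}
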